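# Uniform sparse recovery from s log N (log log N)⁹ random Fourier samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rudelson and Vershynin stated the conjecture that O(s log N) random rows of the N×N discrete Fourier matrix suffice to recover all s-sparse vectors by ℓ₁-minimization. We prove this up to a factor (log log N)⁹. For s = N^θ with 0 < θ < 1, the best previous bound was of order s log²N. That order is necessary for Walsh matrices, so no argument valid for all bounded orthonormal systems can improve it. Our theorem covers every finite abelian group, and the group enters only through its order and its number of subgroups. As an application, nonnegative least squares is uniformly robust at the same sampling rate for 0/1 matrices whose rows are random square waves.

## 1. Introduction

### Previous results

Kueng and Jung [KJ] showed that a robust null space property, together with a positive linear combination of the rows, lets plain nonnegative least squares recover all nonnegative sparse vectors. They verified both conditions for matrices with O(s log(eN/s)) rows and independent 0/1 entries. The main ingredient is a uniform *lower* bound on ‖Ax‖₂ over nearly sparse x.

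A central question in compressed sensing is whether structured rows do as well as unstructured ones. The basic case is a random set of rows of the Fourier matrix of ℤ_N. For one fixed s-sparse vector, O(s log N) rows suffice [CRT]. Rudelson and Vershynin [RV, §III] call the number needed for all s-sparse vectors at once "the central remaining problem", with conjectured answer O(s log N). The following numbers of rows are known to suffice, up to constants.

| Source | Rows |
|---|---|
| Candès–Tao [CT] | s log⁶N |
| Rudelson–Vershynin [RV] | s log²s · log(s log N) · log N |
| Cheraghchi–Guruswami–Velingker [CGV] | s log³s · log N |
| Bourgain [B] | s log s · log²N |
| Haviv–Regev [HR] | s log²s · log N |
| Burstein–Iosevich–Krause [BIK], 2026 | s log(2s) · log(2eN/s) |

All these bounds also apply to the Walsh matrix, the Fourier matrix of ℤ₂ⁿ. For that matrix, Błasiok, Lopatto, Luh, Marcinek and Rao [BLLMR] proved that order s log s log(N/s) rows are necessary when min(s, N/s) ≥ log^C N. Thus [BIK] is optimal in its generality, and further progress must distinguish ℤ_N from ℤ₂ⁿ.

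### New results

Let G be an abelian group of order N ≥ 16. Write Γ for its dual group and χ_ξ (ξ∈Γ) for the characters. Let ν(G) be the number of subgroups of G. For x∈ℂ^Γ put
$$Ux=\sum_{\xi}x(\xi)\chi_\xi .$$

**Theorem 1.** For each ε∈(0,1) there are C_ε, c_ε > 0 with the following property. Let 1 ≤ s ≤ N and
$$m\ge C_\varepsilon\, s\,\log\big(N\nu(G)\big)\,(\log\log N)^9 .$$
Let t₁,…,t_m be independent uniform points of G or, if m ≤ N, a uniformly random m-element subset. Then, with probability at least 1−2exp(−c_ε m/s),
$$\frac1m\sum_{i=1}^m|Ux(t_i)|^2\ \ge\ (1-\varepsilon)\|x\|_2^2\qquad\text{for all $s$-sparse }x\in\mathbb C^\Gamma .$$

If G is generated by r elements, then so is every subgroup, and hence ν(G) ≤ N^r. So s log N (log log N)⁹ samples, up to a constant, suffice for the Fourier transform of any length in any fixed dimension.

Let tail_s(x) denote the ℓ₁-distance from x to the s-sparse vectors.

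**Corollary 2.** Let G = ℤ_N, let m ≥ Cs log N(log log N)⁹, and let A = m^{-1/2}(χ_ξ(t_i))_{i,ξ}. With probability at least 1−2e^{−cm/s}, the following holds for all x and all y with ‖y−Ax‖₂ ≤ η. Every minimizer x^♯ of ‖z‖₁ subject to ‖Az−y‖₂ ≤ η satisfies
$$\|x^\sharp-x\|_2\le C\big(\mathrm{tail}_s(x)/\sqrt s+\eta\big).$$

For s ≤ N^{1−c} this is optimal up to the iterated logarithms, since uniform ℓ₁-recovery needs order s log(N/s) rows for any matrix [FR, Ch. 10]. The bound improves on [BIK] whenever min(s, N/s) ≥ exp((log log N)^{10}) and N is large. Outside this range, [BIK] is already within a power of log log N of the conjecture.

The next theorem gives the guarantee of [KJ] for 0/1 matrices that use 2 log₂N random bits per row instead of N.

**Theorem 3.** Let N ≥ 16 be a power of two, and let (t_i,b_i) be independent and uniform in ℤ_N². Put
$$A_{i\xi}=\mathbf 1\big[(t_i\xi+b_i)\bmod N<N/2\big].$$
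If m ≥ Cs log N(log log N)⁹, then with probability at least 1−3e^{−cm/s} the following holds for all x ≥ 0 and all y∈ℝ^m. Every minimizer x^♯ of ‖Az−y‖₂ over z ≥ 0 satisfies
$$\|x^\sharp-x\|_2\le C\left(\frac{\mathrm{tail}_s(x)}{\sqrt s}+\frac{\|y-Ax\|_2}{\sqrt m}\right).$$

We do not remove the factor (log log N)⁹, so the exact conjecture remains open. Also, the works in the table prove the two-sided restricted isometry property. We prove its lower half, which is all that these recovery results require.

### Idea of the proof

Let x be an s-sparse unit vector, and put K = s/λ². Maurey's empirical method describes the level set {|Ux|>λ} approximately by about K log λ frequencies. We replace the factor log λ by a power of log log N.

- **Large K.** We sample on both the frequency side and the physical side. Each sample gives a set containing most of the true one, together with many false positives. The key estimate says that the Fourier submatrix joining the two sets of false positives has small norm. This lets us discard the false positives without further information.
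- **Small K.** The relevant frequencies have large additive energy, so they can be covered by low-dimensional coset progressions. Naming the subgroups in these progressions is the only place where ν(G) enters.

We then combine the levels and pass to the random sample by a martingale argument.

The decomposition into levels follows [B, HR]. The use of one potential across all levels (Lemma 4) is the idea of [BIK], implemented here with the p-norm algorithm of online learning [GLS]. The submatrix estimate is inspired by random paving [BT].

## 2. Conventions and tools

Fix a power of two δ ≤ 1/16. Put
$$L=\max(\log N,L_0),\qquad \ell=\log L,\qquad \mathcal H=L+\log\nu(G),$$
where L₀ is sufficiently large in terms of δ. The constants C, and those implied by O(·) and ≲, are absolute.

Norms on G use the uniform probability measure μ, and norms on Γ use counting measure. Thus U is unitary. Inner products are linear in the first argument. We identify a function with the operator of multiplication by it.

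### Cost

A *word* is an element of G or Γ, a subgroup of Γ, an integer in [0,e^L], or a separator. An object has *cost* k if a fixed deterministic procedure, the *decoder*, produces it from at most k words.

The decoder knows G, s and δ, but not the vector being described. It may use exhaustive search. Since Γ has ν(G) subgroups, a decoder has at most $e^{C\mathcal Hk}$ outputs of cost k.

### Maurey sampling

Consider a combination Σc_iχ_i of characters, where |c_i| ≤ Dp_i and Σp_i ≤ 1. Choose the index i with probability p_i. Then choose ζ∈{±1±√−1} with conditional mean c_i/(Dp_i), and output Dζχ_i. With the remaining probability, output 0.

An *a-sample* is the average of a independent outputs. It has mean Σc_iχ_i and, given D, cost O(a). By Hoeffding's inequality, at each point
$$\mathbb P\big(|\text{sample}-\text{mean}|\ge r\big)\le4\exp\big(-ar^2/(8D^2)\big).\tag{1}$$

We sample two kinds of functions.

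- The function Uy, where ‖y‖₁ ≤ 2√σ. Here D = 2√σ and p = |y|/D.
- The function $h_{T,u}(\xi)=\mathbb E_{t\in T}\,u(t)\overline{\chi_\xi(t)}$, where T⊂G and |u| ≤ 1. Here D = 1 and p is uniform on T.

Clearly |h_{T,u}| ≤ 1, and Parseval's identity gives
$$\|h_{T,u}\|_2^2\le1/\mu(T).\tag{2}$$

### A regret inequality

Let q ≥ 2, let q′ be its conjugate exponent, and put Φ(θ) = ‖θ‖_q²/2 on ℂ^Γ. The standard smoothness inequality for ℓ_q is
$$\Phi(\theta+w)\le\Phi(\theta)+\operatorname{Re}\langle\nabla\Phi(\theta),w\rangle+\tfrac{q-1}2\|w\|_q^2 .$$
Let (q−1)‖w_k‖_q² ≤ B, let c_k∈ℂ, and let ρ > 0. Define
$$\theta_k=\sum_{i\le k}c_iw_i,\qquad x_k=\rho\nabla\Phi(\theta_{k-1}).$$
Sum the smoothness inequality over k and use Re⟨x,θ⟩ ≤ ‖x‖²_{q′}/(2ρ)+ρΦ(θ). For every x this gives
$$\sum_k\operatorname{Re}\,\bar c_k\langle x-x_k,w_k\rangle\le\frac{\|x\|_{q'}^2}{2\rho}+\frac{\rho B}2\sum_k|c_k|^2 .\tag{3}$$

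**Lemma 4 (known frequency sets).** Let σ ≥ 1 and R ≥ e, and suppose ‖z‖₁ ≤ 2√σ and ‖z‖₂² ≤ R. Let Σ₁,…,Σ_J⊂Γ have size at most Rσ, and let λ₁,…,λ_J > 0. Then there are functions v_j and integers n_j ≥ 0 with
$$\|v_j-U(z1_{\Sigma_j})\|_\infty\le\lambda_j,\qquad\sum_jn_j\lambda_j^2\lesssim\sigma\log R .$$
Given σ, R and (Σ_i,λ_i) for i ≤ j, the tuple (v₁,…,v_j) has cost $O(\sum_{i\le j}(1+n_i))$.

*Proof.* Take q = 2 log R, B = eqσ^{2/q} and ρ = 1/B. Interpolation gives
$$\|z\|_{q'}^2\le\|z\|_1^{2-4/q}\|z\|_2^{4/q}\le4e\sigma^{1-2/q}.$$

Run stages j = 1,…,J without resetting θ. In stage j, suppose some t has |U((z−x_k)1_{Σ_j})(t)| > λ_j. Put $w_k(\xi)=\overline{\chi_\xi(t)}1_{\Sigma_j}(\xi)$, so that (q−1)‖w_k‖_q² ≤ B. Choose c_k to be λ_j times a fourth root of unity such that
$$\operatorname{Re}\bar c_k\langle z-x_k,w_k\rangle\ge\lambda_j^2/\sqrt2 .$$
Record t and the root of unity, and update θ. When no such t exists, put v_j = U(x_k1_{Σ_j}) and end the stage.

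If stage j makes n_j updates, then (3) gives
$$(\sqrt2-1)\sum_jn_j\lambda_j^2\le B\|z\|_{q'}^2\lesssim\sigma\log R.$$
In particular, the process terminates. The decoder replays the updates from the records. ∎

### Concentration

**Lemma 5.** Let M be a Hermitian d×d function of independent variables Z₁,…,Z_a. Write 𝔼_k for expectation over Z_k alone. Suppose that for each k there is a Hermitian M_k, not depending on Z_k, such that always
$$\|M-M_k\|\le b,\qquad\|\mathbb E_k(M-M_k)^2\|\le v.$$
Then ‖M−𝔼M‖ ≲ √(avL)+bL with probability at least 1−2de^{−3L}.

*Proof.* The k-th Doob martingale difference of M equals that of M−M_k, so it has norm at most 2b. Since (𝔼Y)² ⪯ 𝔼Y² for Hermitian Y, its conditional second moment is at most vI. The matrix Freedman inequality [T] now gives
$$\mathbb P(\|M-\mathbb EM\|\ge r)\le2d\exp\Big(-\frac{r^2/2}{av+2br/3}\Big).\qquad∎$$

### Additive structure

A *progression of dimension d* will mean a set
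$$\xi_0+H+\{n_1\xi_1+\dots+n_d\xi_d:\ |n_i|\le N_i\}\subset\Gamma,$$
where H is a subgroup. It has cost O(d+1). Let 𝓔(S) be the number of solutions of ξ₁+ξ₂ = ξ₃+ξ₄ in S.

**Lemma 6.** If Q ≥ 2 and 𝓔(S) ≥ |S|³/Q > 0, then some progression P of dimension O(log⁶Q) satisfies
$$|P|\le Q^C|S|,\qquad|P\cap S|\ge\exp(-C\log^7Q)|S|.$$

*Proof.* The Balog–Szemerédi–Gowers theorem [TV, Ch. 2] gives S′⊂S with |S′| ≥ Q^{−C}|S| and |S′+S′| ≤ Q^C|S′|.

Sanders [S, Theorem 1.1] proves the following in every abelian group. If |S′+S′| ≤ Q′|S′|, then 2S′−2S′ contains a progression P₀ of dimension O(log⁶2Q′) and size at least exp(−O(log⁷2Q′))|S′|.

The Plünnecke–Ruzsa inequalities [TV, Ch. 6] give
$$|P_0|\le|S'-P_0|\le|3S'-2S'|\le Q^C|S'|.$$
By averaging, some translate of P₀ contains at least |S′||P₀|/|S′−P₀| points of S′. ∎

## 3. Describing one level

In this section σ is an integer in [1,N], and λ is a power of two in [δ², 2√N]. We put K = σ/λ² and fix a vector z with
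$$\|z\|_1\le\sqrt\sigma,\qquad\|z\|_2\le1.$$
Naming σ and λ costs O(1).

**Lemma 7 (containers).** Let T⊂{|Uz|>λ} satisfy μ(T) ≥ L^{−2}λ^{−2}. Then there is a set T* of cost O(Kℓ⁷) with
$$\mu(T\cap T^*)\ge\mu(T)/2,\qquad\mu(T^*)\le e^{C\ell^7}\lambda^{-2}.$$

*Proof.* Since T is nonempty and |Uz| ≤ √σ, we have K > 1.

### Step 0: moving the frequencies into a large spectrum

Put γ = λ/100 and τ = γ/√σ = 1/(100√K). Let y minimize the convex function
$$\mathbb E_{t\in T}|Uy(t)-Uz(t)|+\tau\|y\|_1+\tfrac\gamma2\|y\|_2^2 .$$
Its value at z is at most 3γ/2. Therefore
$$\|y\|_1\le2\sqrt\sigma,\qquad\|y\|_2^2\le3,\qquad|Uy|>\lambda/2\ \text{ on at least 97\% of }T,\tag{4}$$
the last by Markov's inequality.

The subgradient condition at y provides a function u on T with |u| ≤ 1 such that h = h_{T,u} satisfies h+τy/|y|+γy = 0 on supp y. Thus
$$|h|\ge\tau\ \text{ on }\operatorname{supp}y,\qquad\|y\|_\infty\le1/\gamma.\tag{5}$$

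Define S₀ = {|h| ≥ τ/4} and T₀ = {|Uy| ≥ λ/8}. By (2) and (4),
$$|S_0|\le160000\,L^2\sigma\le L^3\sigma,\qquad\mu(T_0)\le192/\lambda^2.\tag{6}$$

### Case A: K ≥ L²⁰

Let a = ⌈C₁Kℓ⌉, with C₁ a large constant. Let h̃ and F be independent a-samples of h and Uy, respectively. Define the normalized errors and their bad sets:
$$X=\frac{4(\tilde h-h)}\tau,\qquad Y=\frac{8(F-Uy)}\lambda,\qquad S_{\rm bad}=\{|X|\ge1\},\qquad T_{\rm bad}=\{|Y|\ge1\}.$$

Each of X and Y is a fixed function plus a independent summands. Each summand is a character times a scalar α_k, with |α_k| ≤ β := C√K/a. Note that aβ² ≲ 1 and β ≲ K^{−1/2}.

Fix a smooth function φ:ℂ→[0,1] that vanishes for |w| ≤ 1/2 and equals 1 for |w| ≥ 1. Taylor's formula gives
$$\varphi(w+d)-\varphi(w)=\operatorname{Re}(b(w)d)+O(|d|^2),\qquad|b(w)|\le C.\tag{7}$$
By (1) and the choice of C₁, for all ξ and t,
$$\mathbb E\varphi(X(\xi))\le L^{-10},\qquad\mathbb E\varphi(Y(t))\le L^{-10}.\tag{8}$$

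Let p = |y|/(2√σ) be the weights used to sample F. By (4), ‖p‖₂² ≤ 1/σ.

**Claim 1.** With probability at least 0.99, for every ξ₀∈Γ and both signs,
$$\sum_\xi p(\xi)1_{S_{\rm bad}}(\xi_0\pm\xi)\le L^{-8}.\tag{9}$$

Fix ξ₀ and the sign. The left side is at most M = Σ_ξ p(ξ)φ(X(ξ₀±ξ)), and 𝔼M ≤ L^{−10}. Define M_k by deleting the k-th summand of X, whose sampled point is t_k∈T. By (7),
$$M-M_k=\operatorname{Re}\Big(\alpha_k\sum_\xi p(\xi)b_\xi\overline{\chi_{\xi_0\pm\xi}(t_k)}\Big)+O(\beta^2).$$
The numbers b_ξ are bounded and do not depend on the k-th summand. Hence |M−M_k| ≲ β. Since t_k is uniform on T, Parseval's identity gives
$$a\,\mathbb E_k(M-M_k)^2\lesssim a\beta^2\frac{\|p\|_2^2}{\mu(T)}+a\beta^4\lesssim\frac{L^2}K .$$
By Lemma 5, M ≤ L^{−10}+C√(L³/K) ≤ L^{−8}, except with probability 2e^{−3L}. A union bound over the 2N choices proves the claim.

**Claim 2.** Condition on any h̃ satisfying (9). With probability at least 0.99,
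$$\|1_{T_{\rm bad}}\,U\,1_{S_{\rm bad}}\|^2\le L^{-3}.\tag{10}$$

Let $\Pi=U1_{S_{\rm bad}}U^*$, an orthogonal projection, and let M = Πφ(Y)Π. The left side of (10) is at most ‖M‖. By (8), ‖𝔼M‖ ≤ L^{−10}.

Define M_k by deleting the k-th summand α_kχ_{ξ_k} of Y. By (7), with an error measured in operator norm,
$$M-M_k=\tfrac12(V+V^*)+O(\beta^2),\qquad V=\alpha_k\,\Pi\,b\,\chi_{\xi_k}\Pi .$$
Here b is a bounded function on G that does not depend on the k-th summand. In particular ‖M−M_k‖ ≲ β.

The operator $\bar\chi_\xi\Pi\chi_\xi$ is the Fourier multiplier with symbol $1_{S_{\rm bad}}(\,\cdot+\xi)$. So (9) yields
$$\mathbb E_kV^*V\preceq\beta^2\,\Pi\,\bar b\,\Big(\sum_\xi p(\xi)\,\bar\chi_\xi\Pi\chi_\xi\Big)\,b\,\Pi\preceq C\beta^2L^{-8}I .$$
The other sign in (9) gives the same bound for 𝔼_kVV*. Since (V+V*)² ⪯ 2(V*V+VV*), we obtain
$$a\|\mathbb E_k(M-M_k)^2\|\lesssim L^{-8}+1/K\lesssim L^{-8}.$$
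By Lemma 5, ‖M‖ ≤ L^{−10}+CL^{−7/2} ≤ L^{−3}, except with probability 2Ne^{−3L}. This proves the claim.

**Choosing the samples.** By the two claims, (8) and Markov's inequality, we can fix h̃ and F for which (10) holds and
$$\mu(T\cap T_{\rm bad})\le0.01\,\mu(T),\qquad\|y1_{S_{\rm bad}}\|_2^2\le L^{-3}.\tag{11}$$
Give h̃ and F to the decoder, at cost O(Kℓ). It forms
$$S'=\{|\tilde h|\ge\tau/2\},\qquad T'=\{|F|\ge\lambda/4\}.$$
The definitions and (5) imply
$$S'\subset S_0\cup S_{\rm bad},\qquad T'\subset T_0\cup T_{\rm bad},\tag{12}$$
$$\operatorname{supp}y\subset S'\cup S_{\rm bad},\qquad\{|Uy|>\lambda/2\}\subset T'\cup T_{\rm bad}.\tag{13}$$

**Discarding the false positives.** The decoder takes the first pair (S₁,T₁), in a fixed ordering, such that
$$|S_1|\le L^3\sigma,\qquad\mu(T_1)\le192/\lambda^2,\qquad\|1_{T'\setminus T_1}U1_{S'\setminus S_1}\|^2\le L^{-3}.$$
Such a pair exists, because (S₀,T₀) qualifies by (6), (10) and (12). The pair found need not be (S₀,T₀), and finding it costs no words.

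Split y−y1_{S₁} into its parts inside and outside S′. By (11) and (13),
$$\|1_{T'\setminus T_1}U(y-y1_{S_1})\|_2\le L^{-3/2}\|y\|_2+\|y1_{S_{\rm bad}}\|_2\le3L^{-3/2}.$$
So the points of T′∖T₁ at which |U(y−y1_{S₁})| ≥ λ/4 have measure at most 144L^{−3}λ^{−2} ≤ 0.01μ(T).

By (4), (11) and (13), at least 96% of T lies in T′∩{|Uy|>λ/2}. Hence at least 95% of T lies in
$$T_1\cup\{|U(y1_{S_1})|>\lambda/4\}.$$

Apply Lemma 4 to y, with the single set S₁ and R = L³. At further cost O(Kℓ), it gives v with ‖v−U(y1_{S₁})‖_∞ ≤ λ/16. Put
$$T^*=T_1\cup\{|v|>\lambda/8\}.$$
This set contains 95% of T. By Chebyshev's inequality, its measure is at most (192+768)/λ².

### Case B: K < L²⁰

We first show that large subsets of supp y have large energy, as in Shkredov's work on large spectra [Sh]. Let S⊂supp y. By (5), suitable unimodular coefficients c_ξ satisfy
$$\tau|S|\le\sum_{\xi\in S}c_\xi h(\xi)\le\mathbb E_{t\in T}\Big|\sum_{\xi\in S}c_\xi\overline{\chi_\xi(t)}\Big|\le\Big(\frac{\mathcal E(S)}{\mu(T)}\Big)^{1/4}.$$
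If |S| ≥ λ²/300, it follows that 𝓔(S) ≥ τ⁴μ(T)|S|⁴ ≥ L^{−43}|S|³.

Start with S = supp y. While |S| ≥ λ²/300, apply Lemma 6 and remove the block P∩S from S. This decomposes y as y₀+Σ_{i≥1}y_i, where y_i is the restriction of y to the i-th block and y₀ is the remainder. By (4)–(6), the following hold.

- Each block lies in a progression of dimension O(ℓ⁶) and size at most L^Cσ.
- Each block has at least $e^{-C\ell^7}\lambda^2$ points. Since |supp y| ≤ L²³λ², there are at most $e^{C\ell^7}$ blocks.
- The remainder satisfies ‖Uy₀‖_∞ ≤ ‖y₀‖₁ ≤ √(3λ²/300) = λ/10.

Now sample whole blocks. Let Z = 2√σ·y_i/‖y_i‖₁ with probability ‖y_i‖₁/(2√σ) for each i ≥ 1, and let Z = 0 otherwise. Then 𝔼Z = y−y₀ and |UZ| ≤ 2√σ. By (5),
$$\mathbb E\|Z\|_2^2=2\sqrt\sigma\sum_{i\ge1}\frac{\|y_i\|_2^2}{\|y_i\|_1}\le200\sqrt K\cdot\#\{\text{blocks}\}\le e^{C\ell^7}.$$

Let ỹ be the average of ⌈CK⌉ independent copies of Z. By Chebyshev's and Markov's inequalities, some realization satisfies $\|\tilde y\|_2^2\le e^{C\ell^7}$ and |Uỹ−U(y−y₀)| ≤ λ/10 on 99% of T. For this realization, |Uỹ| > λ/4 on 96% of T. Also ‖ỹ‖₁ ≤ 2√σ.

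The union of the progressions belonging to the sampled blocks contains supp ỹ. It has size at most L^Cσ and cost O(Kℓ⁶). Apply Lemma 4 to ỹ and this set, with $R=e^{C\ell^7}$. At cost O(Kℓ⁷) we obtain v with ‖v−Uỹ‖_∞ ≤ λ/16.

The set T* = {|v|>λ/8} contains 96% of T and has measure at most 256R/λ². ∎

**Proposition 8.** There is a function v of cost O(1+Kℓ⁸) with
$$\mu(|Uz-v|>\lambda)\le2L^{-2}\lambda^{-2}.$$

*Proof.* If K ≤ 1, take v = 0. Otherwise, note that {|Uz|>λ} has measure at most λ^{−2}. Apply Lemma 7 repeatedly to its uncovered part. After O(ℓ) rounds, that part has measure below L^{−2}λ^{−2}. The union E of the containers has cost O(Kℓ⁸), and $\mu(E)\le e^{C\ell^7}\lambda^{-2}$.

Let F be a ⌈C′Kℓ⁷⌉-sample of Uz. For large C′, (1) shows that the expected measure of E∩{|F−Uz|>λ} is at most L^{−2}λ^{−2}. Fix a realization that meets this bound, and put v = F1_E. ∎

## 4. Describing all levels

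Applying Proposition 8 to x separately at every level would lose a factor log s. We avoid this by arranging that each frequency is charged at only O(ℓ) levels.

Let λ₁ be the least power of two that is at least √s. Put λ_{j+1} = λ_j/2, stopping at λ_J = δ². Then J ≤ L. Write K_j = s/λ_j², so that K_j ≥ 4^{j−2}.

**Lemma 9.** For each s-sparse unit vector x there are sets Σ₁⊂…⊂Σ_J⊂Γ of size at most L⁵s such that, for every j, the tuple (Σ₁,…,Σ_j) has cost O(K_jL³) and
$$\mu\big(|U(x1_{\Gamma\setminus\Sigma_j})|>\lambda_j\big)\le L^{-2}\lambda_j^{-2}.\tag{14}$$

*Proof.* Start with Σ = ∅ and process j = 1,…,J. At level j, let r = x1_{Γ∖Σ} and T = {|Ur|>λ_j}. If μ(T) ≤ L^{−2}λ_j^{−2}, put Σ_j = Σ and go to the next level.

Otherwise, let u = Ur/|Ur| on T, let h = h_{T,u}, and let τ = λ_j/(2√s). Then ⟨r,h⟩ = 𝔼_T|Ur| > λ_j. The frequencies with |h| < τ contribute at most τ‖r‖₁ ≤ λ_j/2 to this inner product. By (2) and Cauchy–Schwarz,
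$$\|r1_{\{|h|\ge\tau\}}\|_2\ge\tfrac12\lambda_j\sqrt{\mu(T)}\ge\frac1{2L}.$$

By (1) and a union bound, some O(K_jL)-sample h̃ satisfies ‖h̃−h‖_∞ ≤ τ/4. The set {|h̃| ≥ τ/2} contains {|h| ≥ τ}. By (2), it has at most 64L²s elements. Add it to Σ, and repeat at the same level.

Each addition decreases ‖r‖₂² by at least 1/(4L²). So there are at most 4L² additions over all levels, which gives the bounds on size and cost. ∎

Put Λ_j = 3λ_j/δ. A *code* on a finite set is a collection of families 𝒫_{j,k}, for 1 ≤ j ≤ J and k ≥ 1, with two properties:

- $|\mathcal P_{j,k}|\le e^{C\mathcal Hk}$.
- Each member of 𝒫_{j,k} is a tuple (ψ₁,…,ψ_j) of functions with disjoint supports and |ψ_i| ≤ Λ_i.

Call ψ = ψ₁+…+ψ_J *admissible* if there are integers k_j such that
$$(\psi_1,\dots,\psi_j)\in\mathcal P_{j,k_j}\ \text{ for all }j,\qquad\sum_j\lambda_j^2k_j\le Cs\ell^9 .\tag{15}$$

**Proposition 10.** There is a code on G such that every s-sparse unit vector x has an admissible ψ with ‖Ux−ψ‖₂ ≤ 13δ.

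*Proof.* Put f = Ux and g = ⌈2 log₂L⌉. Take the sets from Lemma 9, and let Σ_j = ∅ for j ≤ 0. At level j, write
$$x=x1_{\Sigma_{j-g}}+z_j+x1_{\Gamma\setminus\Sigma_j},\qquad z_j=x1_{\Sigma_j\setminus\Sigma_{j-g}} .$$
The numbers σ_j = |supp z_j| satisfy Σ_jσ_j ≤ gs.

Approximate the first terms, simultaneously for all j, by Lemma 4 with σ = s and R = L⁵. This gives Σ_jn_jλ_j² ≲ sℓ. Approximate each nonzero z_j by Proposition 8, with σ = σ_j and λ = λ_j. Let v_j be the sum of the two approximations at level j. By (14),
$$\mu(|f-v_j|>3\lambda_j)\le3L^{-2}\lambda_j^{-2}.\tag{16}$$

To produce (v₁,…,v_j), the decoder needs the sets Σ_i only for i ≤ j−g. So this tuple has cost
$$k_j\lesssim4^{-g}K_jL^3+\sum_{i\le j}\big(1+n_i+\sigma_i\ell^8/\lambda_i^2\big).$$
Using Σ_{j≥i}λ_j² ≤ 2λ_i², 4^g ≥ L⁴ and J ≤ L, we get
$$\sum_j\lambda_j^2k_j\lesssim s+s\ell+gs\ell^8\lesssim s\ell^9 .$$

Let E_j be the set of points t for which j is the first index with |v_j(t)| ≥ λ_j/δ. Put ψ_j = v_j on E_j∩{|v_j| ≤ Λ_j}, and ψ_j = 0 elsewhere. The tuple (ψ₁,…,ψ_j) is determined by (v₁,…,v_j). Let 𝒫_{j,k} consist of all such tuples of cost k. This defines a code, and ψ = Σψ_j is admissible.

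It remains to bound the error. Let b(t) be the largest λ_j for which |f(t)−v_j(t)| > 3λ_j, with b(t) = λ_J if there is none. By (16),
$$\|b\|_2^2\le\delta^4+3J/L^2\le2\delta^4.$$
Fix t, and let i be the index with b(t) = λ_i. Then |f(t)−v_j(t)| ≤ 3λ_j for every j < i. Consequently,
$$j\le i\ \text{ and }\ t\notin E_1\cup\dots\cup E_{j-1}\quad\Longrightarrow\quad|f(t)|\le(2/\delta+6)\lambda_j .\tag{17}$$
For j > 1 this follows from level j−1. For j = 1 it follows from |f| ≤ √s. There are now two cases.

- Suppose t∈E_j for some j < i. By (17), |v_j(t)| ≤ (2/δ+9)λ_j ≤ Λ_j, so ψ(t) = v_j(t). Also |f(t)| ≥ (1/δ−3)λ_j. Hence |f(t)−ψ(t)| ≤ 3λ_j ≤ 4δ|f(t)|.
- Otherwise |ψ(t)| ≤ Λ_i, and |f(t)| ≤ Λ_i by (17). Hence |f(t)−ψ(t)| ≤ 6b(t)/δ.

Therefore ‖f−ψ‖₂ ≤ 4δ+6√2·δ ≤ 13δ. ∎

## 5. Passing to the random sample

Proposition 10 controls the error only with respect to μ, and x may depend on the sample. The next result shows that this is enough for a lower bound.

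**Proposition 11.** Let 𝒳 be a finite set with its uniform probability measure and a code. For t∈𝒳, let w_t∈ℂ^Γ satisfy ‖w_t‖_∞ ≤ 1, and put F_x(t) = ⟨x,w_t⟩. Let $m\ge\delta^{-4}s\mathcal H\ell^9$. Draw t₁,…,t_m uniformly from 𝒳, with or without replacement.

With probability at least 1−2exp(−δ⁴m/s), the inequality
$$\frac1m\sum_i|F_x(t_i)|^2\ge\|F_x\|_2^2-\|F_x-\psi\|_2^2-C\delta\tag{18}$$
holds for all x with ‖x‖₁ ≤ √s and ‖F_x‖₂ ≤ 1, and for all admissible ψ.

*Proof.* We may restrict to ‖F_x−ψ‖₂ ≤ 1, since otherwise (18) is trivial. We first use independent Bernoulli selectors n_t with mean π = (1−δ)m/|𝒳|, assuming π ≤ 1. Put ω_t = π+n_t ≤ 2.

**A process that does not depend on x.** Given ψ₁,…,ψ_J, visit the points of supp ψ₁ in a fixed order, then those of supp ψ₂, and so on. Run the process in (3) with the vectors w_t and the parameters
$$q=2L,\qquad B=2eL,\qquad\rho=\delta/(8B).$$
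At the point t, let x_t be the current iterate, and set
$$v_t=\langle x_t,w_t\rangle,\qquad c_t=(\pi-n_t)\psi(t)-\delta\omega_tv_t .$$
For t∈supp ψ_j, the value v_t depends only on (ψ₁,…,ψ_j) and the selectors at earlier points. Define
$$b_t=2\operatorname{Re}\overline{\psi(t)}v_t-|\psi(t)|^2,\qquad W_t=(\pi-n_t)b_t-\delta\omega_t\big(|v_t|^2+|\psi(t)|^2\big).$$

**Probability estimate.** For every real β,
$$e^{-\beta-\beta^2}\le(1+\beta+\beta^2)^{-1}\le1-\beta+\beta^2.$$
It follows that
$$\mathbb Ee^{(\pi-n_t)\beta-\omega_t\beta^2}\le\exp\big(\pi(\beta-\beta^2+e^{-\beta-\beta^2}-1)\big)\le1 .$$

On supp ψ_j we have b_t² ≤ 5Λ_j²(|v_t|²+|ψ(t)|²). Put κ_j = δ/(5Λ_j²), and apply the last display with β = κ_jb_t, conditionally on the earlier selectors. For each fixed tuple (ψ₁,…,ψ_j), this gives
$$\mathbb E\exp\Big(\kappa_j\sum_{t\in\operatorname{supp}\psi_j}W_t\Big)\le1.$$

Let u = δ⁴m/s. By Markov's inequality and a union bound, with probability at least 1−e^{−u}, every tuple in every 𝒫_{j,k} satisfies
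$$\kappa_j\sum_{t\in\operatorname{supp}\psi_j}W_t\le(C\mathcal H+1)k+j+u .$$
On this event, (15) shows that every admissible ψ satisfies
$$\sum_tW_t\lesssim\delta^{-3}s(\mathcal H\ell^9+u)\lesssim\delta m.\tag{19}$$

**Deterministic consequence.** Now take any x as in the statement. Write F = F_x and d = F−ψ, and sum over supp ψ. We have
$$|c_t|^2\le4\omega_t(|\psi(t)|^2+|v_t|^2),\qquad\operatorname{Re}\bar v_tF(t)\le|v_t|^2/4+|F(t)|^2.$$
Inserting these bounds into (3) gives
$$\sum(\pi-n)\operatorname{Re}\bar\psi(F-v)\le\frac{4Bs}\delta+\delta\sum\omega\Big(|F|^2+\frac{|\psi|^2}4-\frac{|v|^2}2\Big).$$
Double this inequality and add Σ(π−n)b to both sides. Since $2\operatorname{Re}\bar\psi F-|\psi|^2=|F|^2-|d|^2$, we get
$$\begin{aligned}\sum(\pi-n)(|F|^2-|d|^2)&\le\frac{8Bs}\delta+\sum W_t+\delta\sum\omega\big(2|F|^2+\tfrac32|\psi|^2\big)\\&\le C\delta m+\delta\sum\omega\big(5|F|^2+3|d|^2\big).\end{aligned}$$
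The second line uses (19) and |ψ|² ≤ 2|F|²+2|d|².

Outside supp ψ we have d = F, so the sums on the far left and far right may be extended to all of 𝒳. Rearrange, and drop the nonnegative term (1−3δ)Σn|d|². This gives
$$(1+5\delta)\sum_tn_t|F(t)|^2\ge(1-\delta)m\big[(1-5\delta)\|F\|_2^2-(1+3\delta)\|d\|_2^2\big]-C\delta m .$$
This proves (18), with the sum taken over the selected points.

**The stated sampling models.** Adding points only increases the sum in (18). The Bernoulli set has more than m points with probability at most e^{−δ²m/2} ≤ e^{−u}. Otherwise it can be extended at random to a uniform m-subset. This handles sampling without replacement.

For sampling with replacement, apply the Bernoulli result to 𝒳×{1,…,M}, with all functions pulled back, and let M→∞. The projected multiset converges in total variation to an independent uniform sample of Poisson size with mean (1−δ)m. That size exceeds m with probability at most e^{−δ²m/2}, and we extend the sample as before. ∎

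## 6. Proofs of the main results

**Proof of Theorem 1.** Apply Proposition 11 with 𝒳 = G, F_x = Ux and the code from Proposition 10. For every s-sparse unit vector, the right side of (18) is at least 1−169δ²−Cδ. Choose δ small in terms of ε. Finally,
$$\mathcal H\ell^9\le C_\delta\log(N\nu(G))(\log\log N)^9.\qquad∎$$

The passage from sparse vectors to all vectors uses a known argument [O, LM].

**Lemma 12.** Let A have columns of norm at most 1. Suppose ‖Av‖₂² ≥ α‖v‖₂² for all k-sparse v, where k ≥ 1+25s/α. Then every v satisfies
$$\|v\|_2\le\frac{\|Av\|_2}{\sqrt\alpha}+\frac{\|v\|_1}{5\sqrt s}.\tag{20}$$

*Proof.* Assume v ≠ 0. Choose ξ with probability |v(ξ)|/‖v‖₁, and form the vector whose only nonzero entry is ‖v‖₁v(ξ)/|v(ξ)|, at position ξ. Let Z be the average of k independent copies. Then Z is k-sparse and 𝔼Z = v. Hence
$$\alpha\|v\|_2^2\le\alpha\,\mathbb E\|Z\|_2^2\le\mathbb E\|AZ\|_2^2\le\|Av\|_2^2+\|v\|_1^2/k .$$
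Take square roots. ∎

Below, if k > N, the preceding results are applied with sparsity N.

**Proof of Corollary 2.** Theorem 1, with ε = 1/2 and sparsity 50s+1, gives (20) with α = 1/2. Let v = x^♯−x. Then ‖Av‖₂ ≤ 2η. The inequality ‖x^♯‖₁ ≤ ‖x‖₁ implies ‖v‖₁ ≤ 2√s‖v‖₂+2 tail_s(x). Insert both bounds into (20) and rearrange. ∎

**Proof of Theorem 3.** Let k = 400s+1. Let sq:ℤ_N→{±1} equal 1 exactly on [0,N/2). Since sq(n+N/2) = −sq(n), its Fourier expansion is
$$\mathrm{sq}(n)=\sum_{r\text{ odd}}c_re^{2\pi irn/N},\qquad\sum_r|c_r|^2=1,\qquad|c_1|=\frac2{N\sin(\pi/N)}\ge\frac2\pi .$$
For a k-sparse unit vector x, with f = Ux, put
$$F_x(t,b)=\sum_\xi x(\xi)\,\mathrm{sq}(t\xi+b)=\sum_{r\text{ odd}}c_re^{2\pi irb/N}f(rt).$$
The terms on the right are orthogonal in b, and every odd r is invertible modulo N. Thus ‖F_x‖₂ = 1.

Take the code of Proposition 10 for sparsity k. Transport it to ℤ_N² by the map ψ ↦ Ψ, where Ψ(t,b) = c₁e^{2πib/N}ψ(t). Orthogonality gives
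$$\|F_x\|_2^2-\|F_x-\Psi\|_2^2=|c_1|^2\big(1-\|f-\psi\|_2^2\big).$$
Since 4/π² > 1/3, Proposition 11 with a small absolute δ shows that
$$\frac1m\sum_i|F_x(t_i,b_i)|^2\ge\frac13$$
for all k-sparse unit x. Hoeffding's inequality and a union bound also give
$$\Big|\frac1m\sum_i\mathrm{sq}(t_i\xi+b_i)\Big|\le\frac1{4\sqrt k}\qquad\text{for all }\xi.\tag{21}$$
Both statements hold with probability at least 1−3e^{−cm/s}. Assume that they do.

By (21), the sample mean of F_x has modulus at most 1/4. Its sample variance is therefore at least 1/3−1/16 > 1/4. Since
$$2(Ax)_i=\sum_\xi x(\xi)+F_x(t_i,b_i),$$
we obtain ‖Ax‖₂²/m ≥ 1/16. Thus (20) holds for A/√m with α = 1/16.

We finish with the positivity argument of [KJ]. Now let x ≥ 0 be arbitrary, let v = x^♯−x, and let S index the s largest entries of x. By (21), the weights d_ξ = (2/m)Σ_iA_{iξ} lie in [3/4,5/4]. They satisfy |Σd_ξv(ξ)| ≤ 2‖Av‖₂/√m. Nonnegativity gives |v| ≤ v+2x, and so
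$$\tfrac34\|v1_{S^c}\|_1\le\sum_{\xi\notin S}d_\xi v(\xi)+\tfrac52\mathrm{tail}_s(x)\le\frac{2\|Av\|_2}{\sqrt m}+\tfrac54\sqrt s\,\|v\|_2+\tfrac52\mathrm{tail}_s(x).$$
Consequently,
$$\|v\|_1\le\tfrac83\sqrt s\,\|v\|_2+C\big(\|Av\|_2/\sqrt m+\mathrm{tail}_s(x)\big).$$
Insert this into (20) for A/√m, and absorb the term (8/15)‖v‖₂ into the left side. Finally, the minimality of x^♯ gives ‖Av‖₂ ≤ 2‖y−Ax‖₂. ∎
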